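\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thr}{\hspace*{-1.1mm}}[section]
\newcommand{\bt}{\begin{thr} {\bf Theorem. }}
\newcommand{\bp}{\begin{thr} {\bf Proposition. }}
\newcommand{\blem}{\begin{thr} {\bf Lemma. }}
\newcommand{\bd}{\begin{thr} {\bf Definition. }}
\newcommand{\brem}{\begin{thr} {\bf Remark. }\rm}
\newcommand{\et}{\end{thr}}
\newcommand{\pr}{{\bf Proof. }}
\newcommand{\ep}{\hspace*{\fill}$\Box$}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\K}{\mathsf K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Ric}{\mathop{\mathrm{Ric}}}
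\newcommand{\Ein}{\mathop{\mathrm{Ein}}\nolimits}
\newcommand{\dv}{\mathop{\mathrm{div}}\nolimits}
\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\im}{\mathop{\mathrm{Im}}}
\begin{document}

\begin{center}
{\bf\Large Nambu--Goto strings as limits of exact solutions\\[1mm]
of Einstein's equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
{\sc Abstract.} We prove that a smooth closed string in a spatially noncompact
vacuum spacetime is a zero-tension limit of self-gravitating strings if and only if
it obeys the Nambu--Goto equation. The self-gravitating strings are exact vacuum
metrics with a conical singularity along the worldsheet. They exist on any
prescribed compact region and converge at the optimal rate. No symmetry or
analyticity is assumed, and the motion may be large. Their curvature, computed by
the diffeomorphism invariant regularization underlying nonlinear generalized
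functions, is the stress tensor of the string.
}

\section{Introduction}

Geroch and Traschen (\cite{GT}) proved that the curvature of a spacetime cannot be
concentrated on a two-dimensional surface if the metric and its inverse are locally
bounded and have locally square integrable derivatives. This excludes from linear
distribution theory the standard model of a cosmic string, a source of tension
$\mu$ carried by a timelike surface $S$. To justify that model for a string moving
in a vacuum spacetime $(\mathcal M,g_0)$, one needs metrics $g_\mu$ with the
following properties.
\begin{itemize}
\item[(i)] $g_\mu$ solves the vacuum equations off $S$ and has the angle deficit
$8\pi\mu$ along $S$.
\item[(ii)] In a nonlinear theory of generalized functions, the Einstein tensor of
$g_\mu$ is $8\pi$ times the stress tensor of the string, in all coordinates.
\item[(iii)] $g_\mu\to g_0$ as $\mu\to0$, on a region which does not depend on
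$\mu$.
\item[(iv)] To first order in $\mu$, $g_\mu-g_0$ solves the linearized field
equations with the string as source.
\end{itemize}
Property (ii) was one of the motives for the diffeomorphism invariant Colombeau
algebra of Farkas, Grosser, Kunzinger and Steinbauer (\cite{FGKS}). For the static
cone it is due to Clarke, Vickers and Wilson (\cite{CVW}, \cite{VW1}; see \cite{SV}
for a survey). These calculations start from a given metric. The subsequent work on
evolution equations in conical spacetimes (\cite{VW2}, \cite{SSV}, \cite{H1})
concerns linear fields. The known exact strings are special: examples are the
travelling waves of Garfinkle (\cite{Ga}) and the initial data for circular loops
in \cite{FIU}. For general motions one lets $S$ be a surface of zero mean curvature
in $(\mathcal M,g_0)$, which is the Nambu--Goto equation, and uses linearized
gravity (cf.\ \cite{Vil}).

It is not even evident that (i) and (iii) are compatible. Vickers (\cite{Vic}) and
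Unruh, Hayward, Israel and McManus (\cite{UHIM}) found that the worldsheet of a
self-gravitating string is totally geodesic, whereas a Nambu--Goto worldsheet in
general is not. The explanation proposed in \cite{UHIM} and \cite{CEV} is that the
string is straight only on extremely small scales. Formal expansions single out the
Nambu--Goto equation in the limit of small deficit (\cite{BCL}; in Riemannian
signature, Lewkowycz and Maldacena \cite{LM}). They do not show that metrics with
(i) and (iii) exist. For point masses, the corresponding existence problem was
solved by Hintz (\cite{H2}), who glues small black holes along timelike geodesics.

We prove that metrics with (i)--(iv) exist for every smooth embedded closed
Nambu--Goto string, on every compact part of a globally hyperbolic vacuum spacetime
with noncompact Cauchy hypersurfaces. Conversely, the Nambu--Goto equation is
necessary (Theorem \ref{main}). The main difficulty is uniformity in $\mu$. The
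transversal vibrations of the string are carried by a singular mode of the
gravitational field which ceases to be square integrable at $\mu=0$, and the bounds
for the linearized problem degenerate accordingly. We show that they lose no more
than a factor $\mu^{-1/2}$ on time intervals of any fixed length.

Section \ref{not} fixes the notation. Section \ref{scheme} states the main theorem
and divides its proof into steps. Section \ref{calc} contains estimates on cones
which are uniform in the angle. An approximate solution is given in section
\ref{approx}, and the linearized equations are solved in section \ref{lin}. The
metrics are constructed in section \ref{constr}, and the converse is proved in
section \ref{char}. Section \ref{source} establishes (ii) and (iv).

\section{Notation and Terminology}\label{not}

{\bf The background.} $(\mathcal M,g_0)$ is a smooth, connected, orientable,
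globally hyperbolic spacetime of dimension four with $\Ric(g_0)=0$ and noncompact
Cauchy hypersurfaces. $S$ is a smooth timelike cylinder, embedded as a closed
subset, which meets every Cauchy hypersurface in a circle. $\cO\subset\mathcal M$
is open and relatively compact.

Restrict a smooth Cauchy temporal function to $S$, call it $t$, and let $y$ be a
periodic coordinate on $S$ which is constant along the gradient lines of $t$. We
write $(y^a)=(t,y)$. An orthonormal normal frame gives Fermi coordinates $(t,y,z)$,
$z=re^{i\theta}$, on a tube around any compact part of $S$. In these,
\begin{equation}\label{fermi}
g_0=\gamma+|dz|^2+\kappa+2n_a\,dy^a\im(\bar z\,dz)+g_2,\qquad
\kappa=\re(\kappa_{ab}z)\,dy^ady^b .
\end{equation}
Here $\gamma$ is the induced metric, the complex tensor $\kappa_{ab}(t,y)$
represents the second fundamental form, $n_a(t,y)$ is the normal connection, and
$g_2$ is smooth and $O(r^2)$. The Nambu--Goto equation is
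$\gamma^{ab}\kappa_{ab}=0$.

The Fermi coordinate $t$ and the temporal function differ by $O(r)$. They can
therefore be joined to a temporal function by a radial cut-off whose derivative is
small compared to $1/r$. Extend $\pa_t$ to a timelike field with $dt(\pa_t)=1$.
Since only a compact part of $\mathcal M$ matters, we replace the slices by the
double of a large compact domain and continue $g_0$ there without regard to the
field equations. We also multiply $g_0$ and the coordinates by large constants.
This leads to the following situation.
\begin{itemize}
\item $M=[0,T]\times\Sigma$, where $\Sigma$ is closed and connected. The slices are
spacelike, $\pa_t$ is timelike, and $\overline\cO\subset\{2<t<T\}$.
\item There is an open set $\Sigma'\subset\Sigma$, not dense, such that
$[0,T]\times\Sigma'$ contains the tube and the causal past of $\overline\cO$.
Near its closure $g_0$ is vacuum.
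\item The tube has radius 5. In it the $z$-derivatives of $g_0$ are bounded by a
number $\delta_0$ which is small compared to the hyperbolicity constants of
$\gamma$.
\end{itemize}
We extend $r$ as a positive smooth function outside the tube. By $\chi$ we denote a
smooth nonincreasing function of $r$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on
$[2,\infty)$, and we put $\chi_\la=\chi(\la r)$.

{\bf The cone.} Let $\alpha=1-4\mu$ and $\nu=1/\alpha=1+\eps$. The number
$\eps\in(0,\frac18]$ is always taken sufficiently small, and {\em no constant
depends on it}. $\cC$ is the cone $r>0$ with metric $dr^2+\alpha^2r^2d\theta^2$ and
local flat coordinate $w=re^{i\alpha\theta}$. Fix a Riemannian product metric on
$M$ which equals $dt^2+dy^2+|dz|^2$ in the tube, with connection $\na_0$. Change
$r\,d\theta$ into $\alpha r\,d\theta$ for $r\le4$, interpolating in $4\le r\le5$.
The connection of the new metric is $\na$. The parts of $\na$, $\na_0$ transversal
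to $S$ are $D$, $D_0$, and $\Delta=4\pa_w\pa_{\bar w}$.

A component of a tensor with respect to $dt,dy,dw,d\bar w$ has {\em spin} $j$ if
the number of its lower indices $w$ exceeds that of its lower indices $\bar w$ by
$j$. It is multiplied by $e^{-2\pi i\alpha j}$ on going around $S$. The holomorphic
powers of spin $j$ are $w^{n\nu-j}$, $n\in\Z$. With respect to the single-valued
form $\vartheta=e^{i\theta}(dr+i\alpha r\,d\theta)$ in place of $dw$, this power
becomes $r^{n\eps}z^{n-j}$, and on spin $j$
\begin{equation}\label{eth}
\pa_w=\frac{e^{-i\theta}}2\Big(\pa_r-\frac{i\nu}r\pa_\theta+\frac{\eps j}r\Big),
\qquad
\pa_{\bar w}=\frac{e^{i\theta}}2\Big(\pa_r+\frac{i\nu}r\pa_\theta-\frac{\eps j}r\Big).
\end{equation}
Tensors belonging to the smooth case $\eps=0$ are carried to the cone by the
isometry $dz\mapsto\vartheta$ of the tensor bundles, interpolated as above. It
differs from the identity by $O(\eps)$ and is suppressed until section
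\ref{source}.

We extend $\pa_y$ to a vector field without zeros on $\Sigma$, which is possible as
the Euler characteristic vanishes. The derivatives $\pa=(\pa_t,\pa_y)$ are called
{\em tangential}.

\bd\label{string}
A {\em string metric of tension $\mu$} on $\cO$ is a Lorentzian $C^1$ metric $g$ on
$\cO\setminus S$ such that $g$, $g^{-1}$, $\na g$ are bounded, $\pa\na g$ is
bounded in the tube, and $\na^2g\in L^2$. It is {\em vacuum} if $\Ric(g)=0$ almost
everywhere. A family $(g_\mu)$ is {\em bounded} if these norms are bounded
independently of $\mu$.
\et

A component with bounded gradient has a limit on $S$, which vanishes if its spin is
$\pm1$ or $\pm2$. Hence every string metric has the form
\begin{equation}\label{conical}
g=\gamma'_{ab}(t,y)\,dy^ady^b+\Omega(t,y)^2(dr^2+\alpha^2r^2d\theta^2)+O(r),
\end{equation}
and its angle deficit is $2\pi(1-\alpha)=8\pi\mu$.

{\bf Norms.} All unknowns and right hand sides are taken to vanish for $t<0$, and
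their derivatives are understood on $-\infty<t<T$. With
$\varpi=r^{-1/4}+\eps r^{\eps-1}$ we put
\begin{eqnarray*}
\|u\|_k&=&\sum_{|\beta|\le k}\tau^{-|\beta|}\|e^{-\tau t}\pa^\beta u\|_{L^2},
\qquad \|u\|_*\ =\ \sup\frac{|u|+|\pa u|}\varpi,\\
\|h\|_X&=&\|h\|_7+\|\na h\|_6+\|\na^2h\|_5+\sup\,(|\na h|+|\pa\na h|).
\end{eqnarray*}
The large parameter $\tau$ will be fixed in Proposition \ref{sum}. We shall often
use that $\|\eps r^{\eps-1}\|_{L^2(r<5)}\le C\sqrt\eps$.

In the tube, and in any flow box of $\pa_y$, fixing the two transversal coordinates
defines a {\em leaf}. If $|u|_k$ denotes the $H^k$ norm on a leaf, then on each leaf
\begin{equation}\label{moser}
|uv|_k\le C(|u|_k\sup|v|+|v|_k\sup|u|),\quad \sup|u|\le C|u|_2,\quad
|h|_6\le C\|h\|_X .
\end{equation}
The first two inequalities are those of Moser and Sobolev. For the third, take the
Fourier transform in $(t,y)$ and apply
$\sup|u|^2\le C\|u\|_{L^2}\|u\|_{H^2}$ in the transversal variables.

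\section{Scheme of construction}\label{scheme}

\bt\label{main}
The following conditions are equivalent.
\begin{itemize}
\item[(a)] $S$ has zero mean curvature in $(\mathcal M,g_0)$.
\item[(b)] On every relatively compact open $\cO\subset\mathcal M$ there is a
bounded family of vacuum string metrics $g_\mu$ of tension $\mu$,
$0<\mu<\mu_0(\cO)$, which converges uniformly to $g_0$ as $\mu\to0$.
\end{itemize}
If (a) holds, the family can be chosen such that $g_\mu-g_0=O(\mu)$ uniformly on
$\cO$, and in $C^1\cap H^2$ on compact subsets of $\cO\setminus S$.
\et

The rate is optimal because the cone angle differs from $2\pi$ by $8\pi\mu$. The
proof consists of the following definitions and statements. In (T1)--(T5) we
assume (a).

{\bf (D1)}\quad The approximate solution is $\hat g=g_0+(m-1)\kappa$, where
$m=1+\chi\cdot(r^\eps-1)$.

{\bf (T1)}\quad $\Ric(\hat g)-\Ric(g_0)=O(\eps(1+|\log r|))$.

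{\bf (D2)}\quad For a one-form $F$ and a metric $g$ let
\[
(\K F)_{pq}=\na_pF_q+\na_qF_p,\qquad
V(g)_p=g^{kl}(\na_kg_{lp}-\tfrac12\na_pg_{kl}).
\]
The reduced Ricci operator is
\[
\cR(g)=-2\Ric(g)+\K V(g)=g^{-1}\cdot\na^2g+Q(g,\na g),
\]
where $Q$ is smooth in $g$ and of degree at most two in $\na g$. Write its
linearization at $\hat g$ as $\hat g^{-1}\cdot\na^2+\cB$. For metrics $g$ with
$\|g-\hat g\|_X\le\eps^{3/4}$ put
\begin{eqnarray*}
A_g(h,F)&=&g^{-1}\cdot\na^2h+\cB h+\K F,\\
\|(h,F)\|&=&\|h\|_X+\|F\|_*+\|\na F\|_* .
\end{eqnarray*}

{\bf (T2)}\quad $A_g(h,F)=f$ can be solved with the loss of a factor $\eps^{-1/2}$.

{\bf (T3)}\quad For more regular $f$ there is no loss.

{\bf (T4)}\quad The error of $\hat g$ can be switched off at early times, without
violating the conservation law over $\Sigma'$.

{\bf (T5)}\quad There is a metric $g$ with $\|g-\hat g\|_X\le C\eps$ which is
vacuum on $\cO\setminus S$.

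{\bf (T6)}\quad (b) implies (a).

Some comments may explain these steps.

{\bf ad (D1):} At distance $r$ from the string the second fundamental form appears
multiplied by $r^\eps$. This factor vanishes on $S$, but it is close to 1 unless
$r$ is exponentially small in $1/\eps$. It reconciles the two descriptions of the
worldsheet mentioned in the introduction.

{\bf ad (D2):} $F$ is a gauge source function in the sense of Friedrich
(\cite{Fr}), but here it is an unknown. With $F=0$ the solutions would contain
multiples of $w^{\nu-2}$, $w^{2\nu-2}$ and $w^{\nu-1}$, whose gradients are
unbounded. These terms are pure gauge, and $F$ is chosen so as to remove them. For
the related role of indicial roots on Riemannian cone-manifolds see \cite{MM}.

{\bf ad (T2):} Removing $w^{\nu-2}$ amounts to displacing the string, and this is
the source of the factor $\eps^{-1/2}$. Treating lower order terms as perturbations
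would therefore give estimates only on time intervals that shrink with $\eps$. We
avoid this by using the diffeomorphism invariance of the Ricci tensor. The idea is
akin to the good unknown of Alinhac (\cite{Al}).

{\bf ad (T4):} This step takes the place of solving the constraint equations and
the compatibility conditions at the string.

\section{Calculus on the cone}\label{calc}

In this section $\|\cdot\|$ is the norm of $L^2(\cC)$, and $H^k$ consists of the
components $u$ with $D^nu\in L^2(\cC)$ for $n\le k$. Sobolev's inequalities hold
uniformly in $\eps$, since $\cC$ is a union of flat sectors. Truncation and a
logarithmic cut-off show that $C_c^\infty(\cC)$ is dense in $H^1$. Integration by
parts therefore gives
\begin{equation}\label{ibp}
\|Du\|=2\|\pa_wu\|=2\|\pa_{\bar w}u\|\quad(u\in H^1),\qquad
\|D^2u\|=\|\Delta u\|\quad(u\in H^2).
\end{equation}

Let $L$ be the self-adjoint operator of the closed form $4\|\pa_{\bar w}u\|^2$. As
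form domain we take $H^1$ for spin 0 and 1, and $H^1+\C\,\chi w^{\nu-2}$ for spin 2.
On $\cC$ we have $Lu=-\Delta u$. For spin 2, $L$ is not the Friedrichs extension.

\blem\label{domain}
Every $u$ of spin $j\in\{0,1,2\}$ in the domain of $L$ has the form
\[
u=u^{\rm reg}+\sum_{n=1}^jc_n\chi w^{n\nu-j},\qquad
\|u^{\rm reg}\|_{H^2}+\sum_{n=1}^j|c_n|\,\|\chi w^{n\nu-j}\|\le C\|(L+1)u\|,
\]
with $c_n$ depending linearly on $u$. For $j=2$ it follows that
$|c_1|\le C\sqrt\eps\,\|(L+1)u\|$.
\et
\pr
Separation of variables shows that no nonzero harmonic component lies in
$L^2(\cC)$. So there are $u_n\in C^\infty_c(\cC)$ with $\Delta u_n\to\Delta u$ in
$L^2$, and $D^2u_n$ converges by (\ref{ibp}). By Rellich's theorem, $D^2$ has closed
range on $H^2(r<3)$. Hence $u$ differs on $r<3$ from an element of $H^2$ by a square
integrable harmonic term.

Expand this term in powers of $w$ and $\bar w$, with a possible logarithm for
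$j=0$. The terms of degree 0 or at least 1 belong to $H^2$ near the vertex. The form
domain excludes the logarithm and all negative degrees, except for $w^{\nu-2}$ if
$j=2$. Apart from the asserted powers this leaves only $b\,\bar w^{2-\nu}$ for
$j=2$. To see that $b=0$, take $v=\chi w^{\nu-2}$. By the definition of $L$,
\[
0=\int Lu\,\bar v-4\int\pa_{\bar w}u\,\overline{\pa_{\bar w}v}
=-4\lim_{\la\to\infty}\int\pa_{\bar w}u\;\bar v\;\pa_w\chi_\la .
\]
Holomorphic terms do not contribute to the limit. Nor does the $H^2$ part, since its
gradient lies in every $L^q$, $2\le q<\infty$. The remaining term gives
$4\pi\alpha(2-\nu)b$, so $b=0$.

It follows that $\pa_{\bar w}u\in H^1$, and (\ref{ibp}) gives
$\|\pa_{\bar w}u\|_{L^4}\le C\|(L+1)u\|$. Let $p=n\nu-j\le\frac14$. Denote by
$u_p(r)$ the angular Fourier coefficient of $u$ which belongs to $w^p$, and by
$v_p(r)$ the corresponding one of $\pa_{\bar w}u$. As $u^{\rm reg}=O(r^{1/2})$ for
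$j=1,2$, we have
\[
u_p(r)=c_nr^p+2r^p\int_0^rv_p(s)s^{-p}ds\qquad(r<1).
\]
By H\"older's inequality the last term is at most $C\|\pa_{\bar w}u\|_{L^4}$. This
proves the bound for $c_n$, and that for $u^{\rm reg}$ follows from (\ref{ibp}).
Finally, $\|\chi w^{\nu-2}\|^2\ge\pi\alpha/\eps$.
\ep

\blem\label{grad}
Let $u\in H^2$ have spin $|j|\le2$ and vanish for $r\ge2$. If
$|\Delta u|\le b+c\,\varpi$ with $b\in L^4$ and a constant $c$, then
$\sup|Du|\le C(\|b\|_{L^4}+c)$.
\et
\pr
By conjugation it suffices to treat $v=\pa_wu$, which has spin $j+1$. Put
$p=(j+1)\eps$ if $j\ge-1$, and $p=1$ if $j=-2$. Then $w^{-p}v$ is a single-valued
function of $w^\nu\in\C\setminus\{0\}$. The Cauchy--Pompeiu formula in this variable
gives
\[
|v(w)|\le C\int_\cC\Big(\frac r{r'}\Big)^p\frac{r'^{\,\eps}}{|w^\nu-w'^{\,\nu}|}\,
|\Delta u(w')| .
\]
There is no contribution from the vertex, because the kernel is $O(r'^{\,\eps-1})$
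there and $v\in L^q$ for all finite $q$. Since $0\le p\le\nu$, the kernel is at most
$C/r'$ unless $r/2\le r'\le2r$, where it is at most $C/{\rm dist}(w,w')$. The claim
follows from H\"older's inequality and $\int_0^2\varpi\,dr\le C$.
\ep

The next lemma transfers tensor fields from the plane to the cone.

\blem\label{transfer}
On $\{r<5\}$ let $F\in W^{1,\infty}$, and let $u\in W^{2,4}$ be a tensor field whose
components of nonzero spin vanish at $z=0$. Put $\Pi u=u+(m-1)(u-u(0))$. Then
\[
\sum_{n\le2}\|D^n\Pi u-D_0^nu\|\le C\sqrt\eps\,\|u\|_{W^{2,4}},\qquad
\sum_{n\le1}\|D^n(mF)-D_0^nF\|\le C\sqrt\eps\,\|F\|_{W^{1,\infty}},
\]
and $|D(mF)|\le C\varpi\|F\|_{W^{1,\infty}}$.
\et
\pr
Only $r\le1$, where $m=r^\eps$, needs attention. The field $u(0)$ is parallel for
both connections, and $u-u(0)$ is $O(r)$ with bounded gradient. By (\ref{eth}),
$D-D_0=\eps(aD_0+b/r)$ with smooth $a(\theta)$, $b(\theta)$. Hence
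\[
|D^2\Pi u-D_0^2u|\le C\eps(1+|\log r|)|D_0^2u|+C\eps r^{\eps-1}\|u\|_{W^{1,\infty}} .
\]
The $L^2$ norm of the right hand side is at most $C\sqrt\eps\,\|u\|_{W^{2,4}}$. The
other terms are estimated in the same way.
\ep

The vanishing condition can always be achieved by a change of gauge. For a symmetric
tensor field $u$ define the real one-form $\xi[u]$ by
\begin{equation}\label{xi}
\xi_a=2\chi\re(u_{az}|_S\,z),\qquad \xi_z=\tfrac12\chi\,u_{zz}|_S\,z .
\end{equation}
For any smooth metric $g$ we have $\Lie_\xi g=\K\xi-2\Gamma\xi$. Here $\xi$ is
identified with a vector field by means of $g$, and $\Gamma=\Gamma(g)$ is the
difference between the connection of $g$ and the background connection. Since
$\xi|_S=0$, the components of nonzero spin of $u-\Lie_{\xi[u]}g$ vanish on $S$.

\section{The approximate solution}\label{approx}

\bt{\bf (T1)}\label{T1}
If $S$ has zero mean curvature, then for all $\beta$
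\[
|\pa^\beta(\Ric(\hat g)-\Ric(g_0))|\le C_\beta\,\eps(1+|\log r|).
\]
Moreover $|\pa^\beta\na\hat g|\le C_\beta$ and
$|\pa^\beta\na^2\hat g|\le C_\beta\varpi$.
\et
\pr
For $r\ge1$ all quantities depend smoothly on $\eps$. For $r<1$ we go through the
terms of (\ref{fermi}). The term $|dz|^2$ becomes $|dw|^2$, the form
$\im(\bar z\,dz)$ becomes $\im(\bar w\,dw)$, and $m\kappa$ is
$\re(\kappa_{ab}w^\nu)dy^ady^b$. By (\ref{eth}), the first two derivatives of $g_2$
change by $O(\eps)$. Thus $\hat g$, $\na\hat g$, $\na^2\hat g$ differ from $g_0$,
$\na_0g_0$, $\na_0^2g_0$ by $O(\eps(1+|\log r|))$, with one exception:
$\pa_w^2\hat g_{ab}$ contains the term $\frac12\nu\eps\kappa_{ab}w^{\nu-2}$, and
$\pa_{\bar w}^2\hat g_{ab}$ contains its conjugate.

The second order part of $-2\Ric(g)_{pq}$ is
\begin{equation}\label{ricci}
g^{kl}(\na_k\na_lg_{pq}+\na_p\na_qg_{kl}-\na_k\na_pg_{lq}-\na_k\na_qg_{lp}).
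\end{equation}
We have $\hat g^{ww},\hat g^{aw}=O(r)$ and $\hat g^{ab}=\gamma^{ab}+O(r)$. Up to
$O(\eps)$, the exceptional term therefore contributes only
$\frac12\nu\eps\gamma^{ab}\kappa_{ab}w^{\nu-2}$, which is zero. Tangential
derivatives do not affect the argument.
\ep

This cancellation is the one which appears in the formal argument of \cite{LM}.

\section{The linearized equations}\label{lin}

\subsection{A single frequency}

Until the end of Proposition \ref{sum}, constants are independent of $\tau$ and
$\la$ unless they are written $C_\tau$, and $\|\cdot\|=\|\cdot\|_0$.

Choose functions $\phi_i$ on $\Sigma$ with $\sum\phi_i^2=1$. The first is supported
in $r<3$ and equals 1 for $r\le1$. Each of the others is supported in a flow box. In
each chart we take $y$ periodic and let the transversal variables range over all of
$\cC$, respectively $\R^2$. Away from the support of $\phi_i$ we cut off $\cB$ and
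$g^{-1}-\hat g^{-1}$. We continue $\hat g^{-1}$ by convex combination with its value
on $S$, respectively with a constant metric. Its $tt$-component stays negative and
its spatial block positive definite, uniformly.

Fix $\varphi\in C_c^\infty(\R^2)$, supported in $t>0$, with integral one and
vanishing moments of orders $1,\dots,20$. For $\la\ge\tau$ let
$\varphi_\la=\la^2\varphi(\la\,\cdot)$. Convolution in $(t,y)$ with $\varphi_\la$
preserves vanishing for $t<0$ and uses no values from $t>T$. Put
\[
G=\hat g^{-1}+\varphi_\la*(g^{-1}-\hat g^{-1}),\qquad
A^\la(h,F)=G\cdot\na^2h+\cB h+\K F .
\]
In a flow box, $A^\la$ denotes only the principal part in coordinates. We have
$|\na G|\le C$ and $|\pa^\beta\na G|\le C\la^{|\beta|-1}$ for $\beta\ne0$. The same
holds for $G-\hat g^{-1}$ with $C\eps^{3/4}$ in place of $C$.

We write $u=O_\la(a)$ if $u$ is tangentially smooth and
$\|\pa^\beta u\|\le C\la^{|\beta|}a$ for all $\beta$ up to a fixed large order. This
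order decreases by a bounded amount in the course of the proof. For functions on $S$
the norm is taken over $S$.

\blem\label{key}
Let $\tau$ be large and $\la\ge\tau$. Assume that $f=\la^{-1}\pa_af^a$ with
$f^a=O_\la(\tau)$, or that $\la=\tau$ and $f=O_\la(\tau)$. Then there are $h$, $F$
with
\[
A^\la(h,F)=f+O_\la(1),\qquad \na^nh=O_\la(\eps^{-1/2}\la^{n-1})\quad(n\le2),
\]
and $|F|_3+|\na F|_3\le C_\tau\eps^{-1/2}\la^5\varpi$. In the region $r\ge2/\la$,
and in a flow box, $F$ vanishes and the factor $\eps^{-1/2}$ is absent.
\et
\pr
{\em Step 1: a wave equation.} We consider the tube first. Let $G_S$ be the limit of
$G$ on $S$, and
\[
P=G_S\cdot\na^2=G_S^{ab}\pa_a\pa_b+c\,\Delta,
\]
where $c=c(t,y)>0$. Put
\[
E=(1-\chi_{\la/2})(G-G_S),\qquad \om=(1-\chi_\la)\Big(\frac r{1+r}\Big)^{1/2},\qquad
\om_0=1-\chi_{2\la}.
\]
Then $E=0$ for $r\le2/\la$, and $|G-G_S-E|\le C/\la$. Moreover
$|E|\le C\delta_0\om^2$ and $|\na E|\le C\om_0$. For $\beta\ne0$ we have
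$|\pa^\beta E|\le C\la^{|\beta|-1}\om^2$ and
$|\pa^\beta\na E|\le C\la^{|\beta|-1}\om_0$. Applying (\ref{ibp}) to $\om u$,
$\om^2u$ and $\om_0u$, we obtain
\begin{equation}\label{weights}
\begin{array}{ll}
\|\om Du\|\le C(\|\pa_{\bar w}u\|+\la^{1/2}\|u\|),\quad&
\|\om^2Du\|\le C(\|\pa_{\bar w}u\|+\|u\|),\\[1mm]
\|\om_0Du\|\le C(\|\pa_{\bar w}u\|+\la\|u\|),&
\|\om^2D^2u\|\le C(\|Lu\|+\la\|u\|).
\end{array}
\end{equation}

A real symmetric tensor is determined by its components of spin 0, 1, 2. On each of
them consider
\[
\cP u=\pa_a(G_S^{ab}\pa_bu)-cLu+\na_k(E^{kl}\na_lu)-\la u .
\]
This is the Euler--Lagrange operator of a quadratic Lagrangian. Its energy on a
slice is
\[
e(t)=\int-(G_S+E)^{tt}|\pa_tu|^2+G_S^{yy}|\pa_yu|^2+4c|\pa_{\bar w}u|^2
+\sum_{k,l\ne t}E^{kl}\na_ku\na_l\bar u+\la|u|^2 .
\]
By (\ref{weights}) and the smallness of $\delta_0$, this is equivalent to
$\int|\pa u|^2+|\pa_{\bar w}u|^2+\la|u|^2$. Apart from the source term, $e'(t)$
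involves only time derivatives of the coefficients. Using (\ref{weights}) again, we
find $e'\le Ce+Ce^{1/2}\|\cP u(t)\|_{L^2}$. For large $\tau$ this gives
\begin{equation}\label{energy}
N_1(u):=\|\pa u\|+\|\pa_{\bar w}u\|+\tau\|u\|\le C\tau^{-1}\|\cP u\| .
\end{equation}

Galerkin's method solves $\cP u=f$ with values in the form domain. If $f$ is
tangentially smooth, so is $u$: one differentiates the Galerkin equations in $t$ and
then takes difference quotients in $y$. Since $E$ vanishes near the vertex, interior
elliptic regularity shows that $u$ and its tangential derivatives take values in the
domain of $L$. Solving the equation for $Lu$ and using (\ref{weights}), we get
\begin{eqnarray*}
N_2(u)&:=&\|Lu\|+\|\om^2\na^2u\|+\|\om_0\na u\|+\|\pa^2u\|+\|\pa u\|\\
&\le&C\big(\|\cP u\|+N_1(\pa u)+\la N_1(u)\big).
\end{eqnarray*}
The bounds for the coefficients imply
\[
\|[\cP,\pa^\beta]u\|\le C\sum_{\beta'<\beta}\la^{|\beta|-|\beta'|-1}N_2(\pa^{\beta'}u).
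\]
Let $\cP u=O_\la(\tau)$ and
$p=\sum_{|\beta|\le n}\la^{-|\beta|}\|\cP\pa^\beta u\|$. The last three
inequalities give $p\le C\tau+C\tau^{-1}p$, and so $p\le C\tau$. Hence
$N_1(\pa^\beta u)\le C\la^{|\beta|}$ and $N_2(\pa^\beta u)\le C\la^{|\beta|+1}$.

In the case $\la=\tau$ we solve $\cP u=f$. Otherwise we solve $\cP u^a=f^a$ and put
$u=\la^{-1}\pa_au^a$, so that $\cP u=f+O_\la(1)$. In both cases $u=O_\la(\la^{-1})$.
By (\ref{weights}) the terms of $\cP u$ of order less than two are then $O_\la(1)$.
We arrive at
\begin{equation}\label{step1}
(G_S+E)\cdot\na^2u=f+O_\la(1),\qquad u=O_\la(\la^{-1}),\qquad Lu=O_\la(\la).
\end{equation}

In a flow box the same argument applies to $\cP=\pa_kG^{kl}\pa_l-\la$, with
$\om=\om_0=1$ and the usual $H^2$ estimate in the plane. There we take $h=u$, $F=0$,
and the proof is complete.

{\em Step 2: the milder singularities.} Apply Lemma \ref{domain} at scale $1/\la$.
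Up to terms whose derivatives of order $n\le2$ are $O_\la(\la^{n-1})$, the tensor $u$
is given by
\[
u_{ww}=c_1\chi_\la(\la w)^{\nu-2}+c_2\chi_\la(\la w)^{2\nu-2},\qquad
u_{aw}=b_a\chi_\la(\la w)^{\nu-1}.
\]
The coefficients are functions on $S$ with $c_1=O_\la(\sqrt\eps)$ and
$c_2,b_a=O_\la(1)$. Let $u^{\rm s}$ be the real tensor determined by the term with
$c_1$. Define a real one-form $Y$ by
\[
Y_w=\frac{c_2\,\chi_\la(\la w)^{2\nu-1}}{2\la(2\nu-1)},\qquad
Y_a=\frac2{\la\nu}\re\big(b_a\chi_\la(\la w)^\nu\big).
\]
Then $\K Y$ reproduces the terms with $c_2$ and $b_a$. All its other terms are
supported in $1\le\la r\le2$ or contain $w^{2\nu-1}$ or $w^\nu$, which are locally
bounded in $H^2$, uniformly in $\eps$. So $h^1=u-u^{\rm s}-\K Y$ satisfies
$\na^nh^1=O_\la(\la^{n-1})$ for $n\le2$.

The commutator $[P,\K]Y$ consists of products of $\pa G_S$ with $\pa^2Y$ and
$\Delta Y$, and is therefore $O_\la(1)$. So is $(G-G_S-E)\cdot\na^2h^1$. The same
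holds for $\cB h^1$: its coefficient of order zero is $O(\varpi)$, and the supremum
of $h^1$ over $\cC$ is $O_\la(1)$. Since $E=0$ on the supports of $Y$ and
$u^{\rm s}$, (\ref{step1}) becomes
\begin{equation}\label{step2}
A^\la(h^1,PY)=f-Pu^{\rm s}+O_\la(1).
\end{equation}

{\em Step 3: displacement of the string.} Put
$\zeta=c_1/(2\eps\la)=O_\la(\eps^{-1/2}\la^{-1})$ and
\[
U_w=\zeta\chi_\la(\la w)^\eps,\qquad
U_a=-\frac2{\la\nu}\re\big(\pa_a\zeta\,\chi_\la(\la w)^\nu\big),\qquad
Z=\K U-u^{\rm s}.
\]
For $\la r\le1$ the only nonzero components of $Z$ are
$Z_{ab}=\pa_aU_b+\pa_bU_a$. Hence $\na^nZ=O_\la(\eps^{-1/2}\la^{n-1})$ for $n\le2$.
For any $Z'$ and $F'$ we have
\begin{equation}\label{step3}
A^\la(-Z-Z',\,PU+F')=Pu^{\rm s}-J,
\end{equation}
where
\[
J=[P,\K]U+(G-G_S)\cdot\na^2Z+G\cdot\na^2Z'+\cB(Z+Z')-\K F' .
\]
The terms involving $U$ and $Z$ are only $O_\la(\eps^{-1/2})$. We shall choose $Z'$
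and $F'$ such that $J=O_\la(1)$.

To this end we compare with the smooth metric
$g^\la=g_0+(\la^{-\eps}-1)\kappa$ on $r\le2/\la$. Its Ricci tensor is
$O(\eps\log\la)$, with all derivatives. In this paragraph all operators are those
of the smooth case, built from $\na_0$ and $g^\la$. Define $U_0$ by the formulas for
$U$, with the same $\zeta$ but with $(\la w)^\eps$, $(\la w)^\nu/\nu$ replaced by
$1$, $\la z$. Put $Z_0=\K U_0$ and $\tilde U=U_0-\xi[\Lie_{U_0}g^\la]$, using
$\chi_\la$ as the cut-off in (\ref{xi}). Let
\[
Z_0'=\Lie_{\tilde U}g^\la-Z_0,\qquad F_0'=V'(g^\la)(Z_0+Z_0')-PU_0,
\]
where $V'$ is the linearization of $V$. The components of nonzero spin of $Z_0$ and
of $Z_0'$ vanish on $S$. In particular, $\xi[\Lie_{U_0}g^\la]$ is determined by
$\Gamma U_0|_S$, and $Z_0'$ has the size of $U_0$. Further,
$V'(g^\la)\K U_0=(g^\la)^{-1}\cdot\na_0^2U_0$ up to terms of first order in $U_0$.
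Therefore
\[
Z_0'=O_\la(\eps^{-1/2}\la^{-2}),\qquad F_0'=O_\la(\eps^{-1/2}\la^{-1}).
\]
All these fields are sums of derivatives of $\zeta$ times smooth functions supported
in $r\le2/\la$, and every derivative costs at most a factor $C\la$. Let $J_0$ be the
expression $J$ formed from these smooth objects. Since $\cR=-2\Ric+\K V$, the
diffeomorphism invariance of the Ricci tensor yields
\begin{equation}\label{invariance}
J_0=\cR'(g^\la)\Lie_{\tilde U}g^\la-\K V'(g^\la)\Lie_{\tilde U}g^\la
=-2\Lie_{\tilde U}\Ric(g^\la)=O_\la(1).
\end{equation}

Now return to the cone. Let $Z'=\Pi Z_0'$ and $F'=mF_0'$, with $\Pi$ and $m$ taken
at scale $1/\la$. Lemma \ref{transfer}, and the explicit formulas for $U$ and $Z$,
gain a factor $\sqrt\eps$ in all differences:
\[
\na^nZ-\na_0^nZ_0=O_\la(\la^{n-1}),\qquad
\na^nZ'-\na_0^nZ_0'=O_\la(\la^{n-2})\qquad(n\le2),
\]
and $\na F'$, $\pa^2U$, $\Delta U$ differ from their smooth counterparts by
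$O_\la(1)$. As for the coefficients, on $r\le2/\la$ we have
$\hat g-g^\la=\la^{-\eps}((\la r)^\eps-1)\kappa$. Together with the bounds for
$G-\hat g^{-1}$ this shows:
\begin{itemize}
\item $G$ and $\pa G_S$ differ from their smooth counterparts by $O(\sqrt\eps)$;
\item $G-G_S$ is $O(1/\la)$ and differs from its counterpart by
$O(\sqrt\eps/\la)$;
\item the coefficients of $\cB$ differ from theirs by $O(\eps(1+|\log\la r|))$,
except for a term $O(\eps r^{\eps-1})$ in the coefficient of order zero.
\end{itemize}
Each tangential derivative costs at most $C\la$. The exceptional term has norm
$O(\sqrt\eps)$ in $L^2(\cC)$, and it multiplies $Z+Z'$, whose supremum over $\cC$ is
$O_\la(\eps^{-1/2})$. Thus each of the five terms of $J$ differs from the
corresponding term of $J_0$ by $O_\la(1)$. By (\ref{invariance}), $J=O_\la(1)$.

By (\ref{step2}) and (\ref{step3}), the pair $h=h^1-Z-Z'$, $F=PY+PU+F'$ satisfies
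the asserted equation. The explicit form of $F$ shows that $|F|_3+|\na F|_3$ is at
most $C_\tau\eps^{-1/2}\la^5(1+\eps(\la r)^{\eps-1})$.
\ep

\subsection{Summation}

Let $\|(h,F)\|'$ denote $\|(h,F)\|$ without the supremum in $\|h\|_X$.

\bp\label{sum}
For a suitable $\tau$, every $f$ with $\|f\|_6<\infty$ equals $A_g(h,F)$ for a pair
with $\|(h,F)\|'\le C_\tau\eps^{-1/2}\|f\|_6$.
\et
\pr
We use a one-sided reproducing formula of the kind introduced by Rychkov
(\cite{Ry}). Let $\la_j=2^j\tau$ and $S_j=\varphi_{\la_j}*$. The operators
$3S_j^2-2S_j^3$ tend to the identity. The difference of two consecutive ones is the
product of $S_j-S_{j-1}$ and
\[
\Psi_j=3(S_j+S_{j-1})-2(S_j^2+S_jS_{j-1}+S_{j-1}^2).
\]
In each chart we therefore have $\phi_if=\sum_{j\ge0}\Psi_jf_j$, where
$f_j=(S_j-S_{j-1})\phi_if$ and $S_{-1}=0$. By Plancherel's theorem and the vanishing
moments,
\[
\sum_j2^{12j}\|f_j\|^2\le C\|f\|_6^2 .
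\]
For $j\ge1$ the kernel of $\Psi_j$ is a rescaling of a fixed test function with
integral zero, and hence a divergence of test functions supported in $t>0$. So Lemma
\ref{key} applies to $\Psi_jf_j$, with all bounds multiplied by $\|f_j\|/\tau$. Let
$(h_j,F_j)$ be the resulting pairs and $(h^{(i)},F^{(i)})$ their sum.

Recall the standard fact that $v_j=O_{\la_j}(2^{-jk}a_j)$ implies
$\|\sum v_j\|_k\le C\|(a_j)\|_{\ell^2}$ for $1\le k\le7$. It gives
$\|(h^{(i)},F^{(i)})\|'\le C_\tau\eps^{-1/2}\|f\|_6$; the series for $F^{(i)}$
converges absolutely by (\ref{moser}). It also gives
\begin{equation}\label{outer}
\|h^{(i)}\|_6+\|\na h^{(i)}\|_6\le C\tau^{-1}\|f\|_6
\qquad\mbox{on $r\ge1$ and in the flow boxes.}
\end{equation}
In the same way, the errors of Lemma \ref{key} add up to at most
$C\tau^{-1}\|f\|_6$.

Next we undo the smoothing of the coefficients. The difference $g^{-1}-G$ is
bounded by $C_\tau\eps^{3/4}\la_j^{-2}$, and $|g^{-1}-G|_6\le C_\tau\eps^{3/4}$ on
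each leaf. By (\ref{moser}), the resulting error has $\|\cdot\|_6$ norm at most
\[
C_\tau\eps^{3/4}\sum_j\big(\|\na^2h_j\|_2+\la_j^{-2}\|\na^2h_j\|_6\big)
\le C_\tau\eps^{1/4}\sum_j2^{5j}\|f_j\|\le C_\tau\eps^{1/4}\|f\|_6 .
\]

Now put $(h,F)=\sum\phi_i\,(h^{(i)},F^{(i)})$. The commutators with the $\phi_i$ and
the terms omitted in the flow boxes are of order at most one in $h^{(i)}$. They are
covered by (\ref{outer}). Altogether,
\[
\|A_g(h,F)-f\|_6\le(C\tau^{-1}+C_\tau\eps^{1/4})\|f\|_6 .
\]
We fix $\tau$ so large that the factor is at most $\frac12$ for small $\eps$.
Repeating the construction on the error and summing the geometric series proves the
proposition.
\ep

\brem\label{smooth}
In the smooth case $\eps=0$, $g=g_0$, the tube can be treated as a flow box. The
same proof then works with 14 in place of 6. It gives $F=0$ and
$\sum_{n\le2}\|\na_0^nh\|_{15-n}\le C\|f\|_{14}$.
\et

\blem\label{lip}
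If $A_g(h,F)=f$, then $\|(h,F)\|\le C(\|(h,F)\|'+\|f\|_*)$.
\et
\pr
Normalize the right hand side to be one, and fix $(t,y)$. For $|\beta|\le3$ the
fields $\pa^\beta h$ are bounded in $H^2$ of the transversal variables. Let $H$ be
the transversal block of $g^{-1}$. The equation shows that $H\cdot D^2h$ is the sum
of a term $O(\varpi)$ and a term bounded in $L^4$. In a flow box the interior
$W^{2,4}$ estimate bounds $Dh$.

In the tube we apply that estimate on discs of radius $r/4$ and sum. As $r\varpi$
and $Dh$ are bounded in $L^4$, so is $rD^2h$. Now $H\cdot D^2=c\Delta+O(r)D^2$ with
$c$ positive and independent of $w$. Hence $\Delta h$ is also of the form
$O(\varpi)+L^4$, and Lemma \ref{grad} bounds $D(\chi h)$.

Finally, differentiate the equation once tangentially. The new term is
$\pa H\cdot D^2h=\pa c\,\Delta h+O(r)D^2h$, which we have just estimated. So the
argument applies to $\pa h$ as well.
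\ep

Proposition \ref{sum} and Lemma \ref{lip} together give

\bt{\bf (T2)}\label{T2}
The equation $A_g(h,F)=f$ has a solution with
\[
\|(h,F)\|\le C(\eps^{-1/2}\|f\|_6+\|f\|_*).
\]
\et

\subsection{Regular sources}

\bt{\bf (T3)}\label{T3}
If $|\pa^\beta f|\le r^{-1/4}$ for $|\beta|\le14$, then $A_g(h,F)=f$ has a solution
with $\|(h,F)\|\le C$.
\et
\pr
Solve the smooth problem $\cR'(g_0)u=f$ by Remark \ref{smooth}. For fixed $(t,y)$,
the interior $W^{2,4}$ estimate and induction on $|\beta|$ show that the fields
$\pa^\beta u$, $|\beta|\le10$, are bounded in $W^{2,4}$ of the transversal
variables. Put
\[
h_0=u-\Lie_{\xi[u]}g_0,\qquad F_0=V'(g_0)\Lie_{\xi[u]}g_0 .
\]
Since $g_0$ is vacuum in the tube, $\cR'(g_0)h_0+\K F_0=f$. The field $F_0$ is smooth
in $z$, and Lemma \ref{transfer} applies to $h_0$, $F_0$ and their tangential
derivatives. It gives $\|(\Pi h_0,mF_0)\|'\le C$.

The leading coefficients of $A_g$ and $\cR'(g_0)$ differ by $O(\eps^{3/4})$ in
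$|\cdot|_6$ on each leaf. By the proof of Theorem \ref{T1}, the other coefficients
differ by $O(\sqrt\eps)$ in $\|\cdot\|_6$. Hence
\[
\|A_g(\Pi h_0,mF_0)-f\|_6\le C\sqrt\eps .
\]
Proposition \ref{sum} removes this error by a pair bounded in $\|\cdot\|'$. Now apply
Lemma \ref{lip} to the sum of the two pairs.
\ep

\section{Construction of the metrics}\label{constr}

\subsection{Switching off the error}

Let $\iota_g$ be the algebraic isomorphism which takes a symmetric tensor $R$ to the
density $\sqrt{|g|}\,(R^{pq}-\frac12g^{pq}\,{\rm tr}_gR)$, the determinant being
taken relative to the background metric. The divergence of such a density is
\[
(\dv_g\Theta)^q=\na_p\Theta^{pq}+\Gamma(g)^q_{kl}\Theta^{kl}.
\]
Choose a cut-off $\sigma$ on $\Sigma$, equal to 1 on $\Sigma'$ and supported where
$g_0$ is vacuum. Choose $\eta(t)$ equal to 1 for $t\le\frac12$ and to 0 for $t\ge1$.
Put $\mathcal E=\sigma\,\iota_{\hat g}\Ric(\hat g)$. By Theorem \ref{T1},
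$\mathcal E$ and its tangential derivatives are $O(\eps(1+|\log r|))$.

\bt{\bf (T4)}\label{T4}
For $\|g-\hat g\|_X\le\eps^{3/4}$ there is a symmetric density $\Theta(g)$,
supported in $0\le t\le2$, such that $\dv_g(\eta\mathcal E+\Theta(g))=0$ on
$([0,T]\times\Sigma')\setminus S$. It satisfies
$|\pa^\beta\Theta(\hat g)|\le C_\beta\eps$ and
\[
\|\Theta(g)-\Theta(\hat g)\|_6+\|\Theta(g)-\Theta(\hat g)\|_*
\le C\eps\|g-\hat g\|_X .
\]
If such metrics $g_n$ converge to $g$ in $H^1$, then $\Theta(g_n)\to\Theta(g)$
weakly.
\et
\pr
By the Bianchi identity for $\hat g$, we have to solve
\[
\dv_g\Theta=e:=-\eta'\,\mathcal E(dt,\cdot)-\eta\,(\Gamma(g)-\Gamma(\hat g))\,\mathcal E
\]
over $\Sigma'$. The source $e$ is supported in $0\le t\le1$. We transport it out of
$\Sigma'$ by means of the ansatz $\Theta=\sum_{n=0}^3d_n\,v_n\otimes v_n$, where
$(v_n)$ is a frame.

For $r\le2$ take
\[
v_0=\pa_r+\delta_1\pa_t,\qquad v_1=\pa_r+\pa_y,\qquad
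v_2=\pa_r+(\alpha r)^{-1}\pa_\theta,\qquad v_3=\pa_r,
\]
with a small $\delta_1>0$. Each $v_n$ has background divergence $1/r$, and
$\na_{v_n}v_n=0$ except for $\na_{v_2}v_2=(v_2-2v_3)/r$. If $\tilde e_n$ are the
components of $\tilde e=e-\Gamma(g)\Theta$ in this frame, the equation reads
\[
v_nd_n+\frac{d_n}r=\tilde e_n\quad(n=0,1),\qquad
v_2d_2+\frac{2d_2}r=\tilde e_2,\qquad
v_3d_3+\frac{d_3}r=\tilde e_3+\frac{2d_2}r .
\]
Integrating along the $v_n$ from $r=0$, we obtain a Volterra system with
\[
N(d)(r)\le\frac Cr\int_0^rN(\tilde e)(s)\,s\,ds .
\]
Here $N$ is the supremum, or the $L^2(dt\,dy\,d\theta)$ norm, of any tangential
derivative on a cylinder $r={\rm const}$. Since $\Gamma(g)$ and $\pa\Gamma(g)$ are
bounded, Picard iteration gives a unique bounded solution. For $g=\hat g$ all its
tangential derivatives are $O(\eps)$.

The difference of the solutions for $g$ and $\hat g$ solves the system for $g$ with
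source $(\Gamma(\hat g)-\Gamma(g))(\eta\mathcal E+\Theta(\hat g))$. By Gronwall's
inequality, this difference and its first tangential derivatives are bounded by
$C\eps\|g-\hat g\|_X$. The estimate in $\|\cdot\|_6$ then follows in the same way,
using (\ref{moser}). The logarithm in $\mathcal E$ is absorbed by the Cauchy--Schwarz
inequality in $s$. We multiply the solution by $\chi$ and are left with a source
supported in $r\ge1$.

Every point of $\{r\ge1\}\subset\Sigma$ can be joined to the exterior of $\Sigma'$
by a polygon avoiding the string, each of whose edges lies in a flow box and is not
parallel to $\pa_y$. For each edge take four independent constant vector fields
$v_n$ close to its direction, with $dt(v_n)\ge0$. The ansatz now gives a Volterra
system in a transversal coordinate, without singular terms, and the same estimates
hold. For a source supported near the start of the edge, the solution is supported
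near the edge and its continuation. Cutting it off at the end point produces a new
source supported near that point. After the last edge the remaining source lies
outside $\Sigma'$.

A finite partition of unity reduces the problem to this case. If the $t$-components
of all $v_n$ are small enough, the supports stay in $0\le t\le2$. Finally, weak
limits of the solutions for $g_n$ solve the systems for $g$, so the last assertion
follows from uniqueness.
\ep

\subsection{The nonlinear equation}

\bt{\bf (T5)}\label{T5}
If $S$ has zero mean curvature, there is a metric $g$ with
$\|g-\hat g\|_X\le C\eps$ and $\Ric(g)=0$ on $\cO\setminus S$.
\et
\pr
We look for $g=\hat g+h$ and $F$ with
\begin{equation}\label{reduced}
\cR(g)-\cR(\hat g)+\K F=f(g):=2\sigma\Ric(\hat g)
-2\iota_g^{-1}(\eta\mathcal E+\Theta(g)).
\end{equation}
The right hand side vanishes for $t<0$. Equation (\ref{reduced}) can be written as
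\[
A_g(h,F)=f(\hat g)+\mathcal N(h).
\]
The term $\mathcal N(h)$ consists of $f(g)-f(\hat g)$, of a quadratic remainder in
$h$ multiplied by $\na^2\hat g$, and of the quadratic remainder of $Q$. By
(\ref{moser}) and Theorems \ref{T1} and \ref{T4},
\[
|\pa^\beta f(\hat g)|\le C_\beta\,\eps r^{-1/4},\qquad
\|\mathcal N(h)\|_6+\|\mathcal N(h)\|_*\le C(\eps+\|h\|_X)\|h\|_X .
\]

Let $\mathbb B$ be the ball $\|h\|_X\le C_0\eps$. It is a compact convex subset of
$L^2$. To $h\in\mathbb B$ assign the set of all $h'$ for which there is an $F$ with
\[
A_{\hat g+h}(h',F)=f(\hat g)+\mathcal N(h),\qquad \|(h',F)\|\le C_0\eps .
\]
This set is convex. Applying (T3) to the first term on the right and (T2) to the
second, we find a solution of norm at most $C\eps+C(1+C_0)^2\eps^{3/2}$. So the set
is nonempty if $C_0$ is large and then $\eps$ is small.

The assignment has a closed graph. Indeed, if $h_n\to h$ in $\mathbb B$, then
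$h_n\to h$ uniformly, and $\na h_n\to\na h$ boundedly and in $L^2$. Along a
subsequence, $\na^2h_n'$ and $\na F_n$ converge weakly in $L^2$, and the norms are
lower semicontinuous. By the fixed point theorem of Kakutani and Fan (\cite{Fan}), a
set-valued self-map of a compact convex subset of a Banach space with closed graph
and nonempty convex values has a fixed point. This solves (\ref{reduced}).

Put $W=V(g)-V(\hat g)+F$. Both $W$ and $\pa_tW$ belong to $H^1$ and vanish for
$t<0$. Over $\Sigma'$, equation (\ref{reduced}) says that
\begin{equation}\label{almost}
2\Ric(g)=\K W+2\iota_g^{-1}(\eta\mathcal E+\Theta(g)).
\end{equation}
The contracted Bianchi identity holds off $S$ for Lipschitz metrics of class $H^2$,
as one sees by mollification. By (T4) it gives $\dv_g\iota_g\K W=0$, and therefore
\[
|\na_k(g^{kl}\na_lW)|\le C(|\na W|+|W|).
\]
Fields vanishing near $S$ are dense in $H^1$. We may thus test this equation with
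Lipschitz multiples of $\pa_tW$, and the usual energy identity holds with no
contribution from $S$.

Choose a smooth metric with slightly wider light cones than $g_0$ for which the
causal past of $\overline\cO$ is still contained in $[0,T]\times\Sigma'$. For small
$\eps$ its cones are also wider than those of $g$. The future boundary of this past
set is an achronal Lipschitz hypersurface, so the energy flux through it has the
favourable sign. Gronwall's inequality gives $W=0$ on $\cO$. Since
$\cO\subset\{t>2\}$, (\ref{almost}) shows that $\Ric(g)=0$ on $\cO\setminus S$.
\ep

The proof of Lemma \ref{lip} shows that $D^2g$ is bounded in $L^4$ on transversal
discs away from $S$. Since $\pa\na g$ is bounded, $g$ is $C^1$ off $S$. By Theorems
\ref{T1} and \ref{T5}, these metrics form a bounded family in the sense of
Definition \ref{string}, and they converge at the rate stated in Theorem \ref{main}.
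Thus (a) implies (b).

\section{Characterization of the worldsheet}\label{char}

The converse is local and needs no rate of convergence.

\bt{\bf (T6)}\label{T6}
If a bounded family of vacuum string metrics on $\cO$ converges uniformly to $g_0$
as $\mu\to0$, then $S\cap\cO$ has zero mean curvature for $g_0$.
\et
\pr
We work in a small tube around a compact part of $S\cap\cO$. Let $g$ be a member of
the family and $G_S$ the limit of $g^{-1}$ on $S$. Then $g^{-1}=G_S+O(r)$ uniformly
in $\mu$, and $G_S$ has only components of spin zero. Take $p=q=w$ in (\ref{ricci}).
The terms with coefficient $G_S^{w\bar w}$ cancel, and those containing a tangential
derivative are bounded. So $\Ric(g)_{ww}=0$ implies that $v=G_S^{ab}\pa_wg_{ab}$
satisfies
\[
|\pa_wv|\le C(1+r|\na^2g|).
\]
Let $v_0(t,y,r)$ be the angular mean of $v$, written with respect to $\vartheta$.
Since $v$ has spin 1, (\ref{eth}) gives
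\[
|\pa_r(r^\eps v_0)|\le Cr^\eps\int_0^{2\pi}(1+r|\na^2g|)\,d\theta .
\]
As $v$ is bounded and $\eps>0$, the function $r^\eps v_0$ vanishes at $r=0$.
Integration and the bound for $\na^2g$ in $L^2$ give
$\|v_0(\cdot,r)\|_{L^2(dt\,dy)}\le Cr$, uniformly in $\mu$.

As $\mu\to0$ we have $G_S^{ab}\to\gamma^{ab}$ uniformly and $\na g\to\na_0g_0$
weakly. The same bound therefore holds for the angular mean of
$\gamma^{ab}\pa_z(g_0)_{ab}$. Letting $r\to0$, we obtain $\gamma^{ab}\kappa_{ab}=0$.
\ep

This completes the proof of Theorem \ref{main}.

\section{The field equations on the string}\label{source}

We now regard string metrics as tensor fields on the smooth manifold $\mathcal M$.
By (\ref{conical}) they are bounded but discontinuous on $S$, and their derivatives
are not square integrable. We write $\Ein$ for the Einstein tensor with one index
raised, $\pi_S$ for the orthogonal projection onto $TS$, and $\delta_S$ for the
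induced area measure of $S$. The stress tensor density of a string of tension $\mu$
is $-\mu\,\pi_S\,\delta_S$.

Recall from \cite{FGKS} that a {\em test object} is a smooth family $\phi(\delta,x)$
of test functions with integral one which is bounded together with all
$x$-derivatives, locally uniformly in $x$ and uniformly in $\delta\in(0,1]$.
Evaluating the embedded components of $g$ on a real test object gives
\[
g^\delta(x)=\int g(x+\delta\xi)\,\phi(\delta,x)(\xi)\,d\xi .
\]
The following proof uses the Gauss--Bonnet theorem in the manner of \cite{CVW}.

\bp\label{assoc}
Let $g$ be a vacuum string metric of tension $\mu$. In any smooth chart, and for any
real test object for which $\det g^\delta$ stays bounded away from zero,
\[
\sqrt{|g^\delta|}\,\Ein(g^\delta)\to-8\pi\mu\,\pi_S\,\delta_S
\qquad\mbox{in $\mathcal D'$ as $\delta\to0$.}
\]
The assumption holds locally for all nonnegative test objects and small $\delta$.
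\et
\pr
Consider first the coordinates $(t,y,z)$, and write (\ref{conical}) as
$g=(\gamma'\oplus q)+e$. The components of $e$ are $O(r)$, their gradients are
bounded, and their second derivatives are $O(r^{-1}+|\na^2g|)$, hence in $L^{3/2}$.
So $g^\delta-(\gamma'\oplus q^\delta)$ is $O(r+\delta)$, with bounded gradient and
with second derivatives bounded in $L^{3/2}$. If $\phi\ge0$, then $q^\delta$ is
uniformly positive, which gives the last assertion.

A derivative of $q^\delta$ of order at most two is $O((r+\delta)^{-n})$ if $n$ of
the differentiations are transversal. Let $k^\delta$ be the Gauss curvature of
$q^\delta$ at fixed $(t,y)$. It follows that
\[
\sqrt{|g^\delta|}\,\Ein(g^\delta)
=-\sqrt{|\gamma'|}\;k^\delta\sqrt{|q^\delta|}\;\pi_S+R^\delta,
\]
with $R^\delta$ bounded in $L^{3/2}$. Since $q$ is flat off the vertex,
$|k^\delta|\le C\delta(r+\delta)^{-3}$. Off $S$ the left hand side tends to zero in
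$L^1_{\rm loc}$, so $R^\delta\to0$ in $L^1_{\rm loc}(\cO)$. By the Gauss--Bonnet
theorem, the integral of $k^\delta\sqrt{|q^\delta|}$ over a fixed disc tends to
$2\pi(1-\alpha)=8\pi\mu$. This proves the claim in the given chart.

A change of chart takes test objects to test objects, for small $\delta$ on compact
sets (\cite{FGKS}, (T6)). In addition it multiplies the kernel by Jacobian factors
which differ from the identity by $O(\delta)$. The terms arising from these satisfy
the bounds stated for $g^\delta-(\gamma'\oplus q^\delta)$, and are absorbed in
$R^\delta$.
\ep

\bp\label{weak}
For the metrics of Theorem \ref{T5}, the family $(g_\mu-g_0)/\mu$ is bounded in
$L^\infty(\cO)$. Each of its weak-$*$ limit points $\dot g$ as $\mu\to0$ solves the
linearized field equations with the Nambu--Goto source:
\[
\sqrt{|g_0|}\,\Ein'(g_0)\dot g=-8\pi\,\pi_S\,\delta_S\qquad\mbox{in }\mathcal D'(\cO).
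\]
\et
\pr
Off $S$ the family is locally bounded in $C^1\cap H^2$, so $\Ein'(g_0)\dot g=0$
there. Near $S$, (D1) and $\|g_\mu-\hat g\|_X\le C\mu$ show that
$\dot g=-8r^2d\theta^2+u$ with $u\in W^{2,3/2}$. Modulo locally integrable terms we
may therefore drop $u$, freeze the coefficients of $\Ein'(g_0)$ on $S$, and keep only
second transversal derivatives. What remains is $-\pi_S$ times the linearized Gauss
curvature of $|dz|^2$ in the direction $-8r^2d\theta^2$. This direction differs from
$-8\log r\,|dz|^2$ by a Lie derivative. The curvature is thus
$4\Delta\log r$, which is $8\pi$ times the Dirac measure. The locally integrable
terms add up to zero, since the equation holds off $S$.
\ep

\brem
Theorem \ref{main} and Propositions \ref{assoc} and \ref{weak} establish (i)--(iv).
The theorem asserts the existence of a family. It does not prescribe the incoming
radiation of order $\mu$, and no uniqueness is claimed. The worldsheet has to be
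smooth and embedded, so for a loop which develops cusps or self-intersections the
result applies to the part of spacetime before they form. Noncompactness of the
Cauchy hypersurfaces was used only in (T4). It cannot simply be omitted from the
statement with rate $O(\mu)$. For a straight closed string at rest in a flat
three-torus, the linearized Hamiltonian constraint integrates to zero, whereas the
source in Proposition \ref{weak} has positive total energy.
\et

\begin{thebibliography}{99}

\bibitem{Al} S.\ Alinhac,
{\it Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires
hyperboliques multidimensionnels,}
Comm.\ Partial Differential Equations {\bf 14} (1989), 173--230.

\bibitem{BCL} B.\ Boisseau, C.\ Charmousis, B.\ Linet,
{\it Dynamics of a self-gravitating thin cosmic string,}
Phys.\ Rev.\ D {\bf 55} (1997), 616--622.

\bibitem{CEV} C.\ J.\ S.\ Clarke, G.\ F.\ R.\ Ellis, J.\ A.\ Vickers,
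{\it The large-scale bending of cosmic strings,}
Classical Quantum Gravity {\bf 7} (1990), 1--14.

\bibitem{CVW} C.\ J.\ S.\ Clarke, J.\ A.\ Vickers, J.\ P.\ Wilson,
{\it Generalised functions and distributional curvature of cosmic strings,}
Classical Quantum Gravity {\bf 13} (1996), 2485--2498.

\bibitem{Fan} K.\ Fan,
{\it Fixed-point and minimax theorems in locally convex topological linear spaces,}
Proc.\ Nat.\ Acad.\ Sci.\ U.S.A.\ {\bf 38} (1952), 121--126.

\bibitem{FGKS} E.\ Farkas, M.\ Grosser, M.\ Kunzinger, R.\ Steinbauer,
{\it On the foundations of nonlinear generalized functions I,} preprint (1999);
Mem.\ Amer.\ Math.\ Soc.\ {\bf 153} (2001), no.\ 729.

\bibitem{Fr} H.\ Friedrich,
{\it On the hyperbolicity of Einstein's and other gauge field equations,}
Comm.\ Math.\ Phys.\ {\bf 100} (1985), 525--543.

\bibitem{FIU} V.\ P.\ Frolov, W.\ Israel, W.\ G.\ Unruh,
{\it Gravitational fields of straight and circular cosmic strings,}
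Phys.\ Rev.\ D {\bf 39} (1989), 1084--1096.

\bibitem{Ga} D.\ Garfinkle,
{\it Traveling waves in strongly gravitating cosmic strings,}
Phys.\ Rev.\ D {\bf 41} (1990), 1112--1115.

\bibitem{GT} R.\ Geroch, J.\ Traschen,
{\it Strings and other distributional sources in general relativity,}
Phys.\ Rev.\ D {\bf 36} (1987), 1017--1031.

\bibitem{H1} P.\ Hintz,
{\it Local theory of wave equations with timelike curves of conic singularities,}
arXiv:2405.10669.

\bibitem{H2} P.\ Hintz,
{\it Gluing small black holes along timelike geodesics I--III,}
preprints (2023--2024).

\bibitem{LM} A.\ Lewkowycz, J.\ Maldacena,
{\it Generalized gravitational entropy,} J.\ High Energy Phys.\ {\bf 08} (2013), 090.

\bibitem{MM} R.\ Mazzeo, G.\ Montcouquiol,
{\it Infinitesimal rigidity of cone-manifolds and the Stoker problem for hyperbolic
and Euclidean polyhedra,} arXiv:0908.2981.

\bibitem{Ry} V.\ S.\ Rychkov,
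{\it On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with
respect to Lipschitz domains,} J.\ London Math.\ Soc.\ {\bf 60} (1999), 237--257.

\bibitem{SSV} Y.\ Sanchez Sanchez, J.\ A.\ Vickers,
{\it Generalised hyperbolicity in spacetimes with string-like singularities,}
arXiv:1602.03584.

\bibitem{SV} R.\ Steinbauer, J.\ A.\ Vickers,
{\it The use of generalised functions and distributions in general relativity,}
arXiv:gr-qc/0603078.

\bibitem{UHIM} W.\ G.\ Unruh, G.\ Hayward, W.\ Israel, D.\ McManus,
{\it Cosmic-string loops are straight,} Phys.\ Rev.\ Lett.\ {\bf 62} (1989),
2897--2900.

\bibitem{Vic} J.\ A.\ Vickers,
{\it Generalised cosmic strings,} Classical Quantum Gravity {\bf 4} (1987), 1--9.

\bibitem{VW1} J.\ A.\ Vickers, J.\ P.\ Wilson,
{\it Invariance of the distributional curvature of the cone under smooth
diffeomorphisms,} Classical Quantum Gravity {\bf 16} (1999), 579--588.

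\bibitem{VW2} J.\ A.\ Vickers, J.\ P.\ Wilson,
{\it Generalised hyperbolicity in conical space-times,} arXiv:gr-qc/9907105.

\bibitem{Vil} A.\ Vilenkin, E.\ P.\ S.\ Shellard,
{\it Cosmic Strings and Other Topological Defects,}
Cambridge University Press, Cambridge, 1994.

\end{thebibliography}
\end{document}
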